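\documentclass{amsart}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\DH}{\mathrm{DH}}

\begin{document}
\title{An Atiyah-Bott formula for the J-flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lejmi-Sz\'ekelyhidi lower bound for the energy of the J-equation is an equality on every polarized manifold. More precisely, for arbitrary K\"ahler classes we show that along the J-flow the distribution of $\Lambda_\omega\alpha$ converges to a measure given by intersection numbers on blowups, and that this measure computes the infimum of the integral of any convex function of $\Lambda_\omega\alpha$. We also show that $\Lambda_\omega\alpha$ converges at every point, and that in the unstable case no test-configuration is optimal.
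\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a connected compact K\"ahler manifold of dimension $n\geq 2$, with two K\"ahler metrics $\omega$ and $\alpha$. The J-flow of Donaldson~\cite{Don99} and Chen~\cite{Chen04} deforms $\omega$ within its class by
\begin{equation}\label{eq:flow}
\frac{\partial}{\partial t}\omega_t=-dd^c\Lambda_{\omega_t}\alpha,\qquad \omega_0=\omega,
\end{equation}
where $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\Lambda_\omega\alpha=n\alpha\wedge\omega^{n-1}/\omega^n$. Write $V=\int_M\omega^n$, and for a subvariety $Y\subset M$ of dimension $p\geq1$ let
\[ c_Y=\frac{p\int_Y\alpha\wedge\omega^{p-1}}{\int_Y\omega^p},\qquad c=c_M. \]
The fixed points of the flow solve the J-equation $\Lambda_\omega\alpha=c$, and the flow converges whenever a solution exists, by Song-Weinkove~\cite{SW08}. Lejmi-Sz\'ekelyhidi~\cite{LS15} conjectured that a solution exists exactly when $c_Y<c$ for all $Y\ne M$. This is now known by the work of G.~Chen~\cite{GChen}, Datar-Pingali~\cite{DP21} and Song~\cite{Song}.

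We are concerned with the unstable case, in which $c_Y>c$ for some $Y$. Suppose first that $\omega\in c_1(L)$ and $\alpha\in c_1(K)$ for ample line bundles $L$ and $K$. In \cite{LS15} an invariant $F_\alpha(\chi)$ is attached to each test-configuration $\chi$ for $(M,L)$, and in analogy with Donaldson's bound for the Calabi functional~\cite{Don05} it is shown that
\begin{equation}\label{eq:LS}
\inf_{\omega'\in c_1(L)}\Vert\Lambda_{\omega'}\alpha-c\Vert_{L^2}\geq\sup_{\Vert\chi\Vert>0}-\frac{F_\alpha(\chi)}{\Vert\chi\Vert}.
\end{equation}
Lejmi and Sz\'ekelyhidi conjectured that equality holds, and they verified this on the blowup of $\mathbf P^3$ in a point, using the description of the flow by Fang-Lai~\cite{FL}. Our first result proves the conjecture, and shows that two natural strengthenings of it always fail. The norms $\Vert\chi\Vert_q$, with $\Vert\chi\Vert_2=\Vert\chi\Vert$, are recalled in Section~\ref{sec:tc}.

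\begin{thm}\label{thm:tc}
\textup{(a)} Equality holds in \eqref{eq:LS}, and both sides are equal to the limit of $\Vert\Lambda_{\omega_t}\alpha-c\Vert_{L^2}$ along the J-flow from any initial metric.

\noindent If this common value is positive, then in addition:

\textup{(b)} the supremum in \eqref{eq:LS} is not attained by any test-configuration;

\textup{(c)} for $1<p<\infty$ with $p\neq2$, and $q=p/(p-1)$, we have
\[ \inf_{\omega'\in c_1(L)}\Vert\Lambda_{\omega'}\alpha-c\Vert_{L^p}>\sup_{\Vert\chi\Vert>0}-\frac{F_\alpha(\chi)}{\Vert\chi\Vert_q}. \]
\end{thm}

There is nevertheless a formula for the infimum for every $p$, and it holds for arbitrary K\"ahler classes. Consider the nef classes of the form $\beta=\pi^*[\omega]-[D]$, where $\pi:M'\to M$ is a finite composition of blowups with smooth centers and $D$ is an effective $\mathbf R$-divisor. These play the role of subsheaves, of rank $\beta^n$ and degree $n\pi^*[\alpha]\cdot\beta^{n-1}$. Define the convex function
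\begin{equation}\label{eq:H}
H(s)=\sup_{\pi,\beta}\left(s\beta^n-n\pi^*[\alpha]\cdot\beta^{n-1}\right)_+,\qquad s\in\mathbf R,
\end{equation}
where $x_+=\max(x,0)$. The number $\zeta=\inf\{s:H(s)>0\}$ is the minimal slope of Datar-Mete-Song~\cite{DMS}. The following is an analogue of the formula of Atiyah-Bott~\cite{AB} for Yang-Mills functionals in terms of the Harder-Narasimhan polygon.

\begin{thm}\label{thm:AB}
Let $[\omega]$ and $[\alpha]$ be any K\"ahler classes, and let $\nu$ be the measure $H''$. Along the J-flow the pushforward of $\omega_t^n$ by $\Lambda_{\omega_t}\alpha$ converges weakly to $\nu$, and for every convex $\Phi:(0,\infty)\to\mathbf R$ we have
\[ \inf_{\omega'\in[\omega]}\int_M\Phi(\Lambda_{\omega'}\alpha)\,\omega'^n=\lim_{t\to\infty}\int_M\Phi(\Lambda_{\omega_t}\alpha)\,\omega_t^n=\int\Phi\,d\nu. \]
The support of $\nu$ is an interval with left endpoint $\zeta$, we have $\nu(\{\zeta\})\geq(n/\zeta)^n[\alpha]^n$, and $\nu([\zeta,s])^{1/n}$ is a concave function of $1/s$ for $s\geq\zeta$.
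\end{thm}

In particular these infima depend on $\alpha$ only through its class. Our third result gives the pointwise behavior of the flow. Let $\mu=\sup_Yc_Y$, where we allow $Y=M$.

\begin{thm}\label{thm:point}
There is a function $\lambda:M\to[\zeta,\mu]$, depending only on $[\omega]$ and $[\alpha]$, such that
\[ \lim_{t\to\infty}\Lambda_{\omega_t}\alpha(x)=\lambda(x)\quad\text{for every }x\in M. \]
For $\zeta<s\leq\mu$ the set $\{\lambda\geq s\}$ is a non-empty proper analytic subset. Moreover $\min_M\Lambda_{\omega_t}\alpha$ increases to $\zeta$, $\max_M\Lambda_{\omega_t}\alpha$ decreases to $\mu$, and the support of $\nu$ is $[\zeta,\mu]$.
\end{thm}

The closest earlier results are the following. Yao~\cite{Yao} asked, for toric manifolds, whether the J-flow minimizes the energy. Datar-Mete-Song~\cite{DMS} proved that it does on certain projective bundles with symmetric metrics, and they proposed that in general the infimum should be governed by a kind of Harder-Narasimhan filtration. Fu~\cite{Fu} proved that $\zeta=c$ if and only if $\mu=c$. Liu~\cite{Liu} proved that $\omega_t$ converges, smoothly outside a proper analytic set $Z$, to a current with trace $\zeta$, and that $\Lambda_{\omega_t}\alpha\to c$ uniformly when $\mu=c$. This covers the semistable case of our convergence statements. In the unstable case a definite part of the volume of $\omega_t$ concentrates along $Z$, and Theorems~\ref{thm:AB} and \ref{thm:point} describe the trace there. We do not study the metric geometry of this concentration.

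For the Calabi functional, Xia~\cite{Xia} proved a sharp lower bound in terms of geodesic rays, by an argument valid for convex functions on Hadamard spaces, and Hisamoto~\cite{His26} recently obtained the sharp bound in terms of test-configurations. Our route to Theorem~\ref{thm:tc}(a) is different. In Section~\ref{sec:measure} we show that the flow has a limiting measure, independent of the initial metric. In Section~\ref{sec:penal} we use a penalized flow to find currents realizing the analogue of the supremum \eqref{eq:H}. In Section~\ref{sec:optimal} we assemble an optimal destabilizer, which is a test curve in the sense of Ross-Witt Nystr\"om~\cite{RWN}, and we prove Theorem~\ref{thm:AB}. The reason that this destabilizer can be approximated by algebraic ones is that $\omega_t$ grows at most exponentially. This bound plays the role that the entropy plays in the work of Li~\cite{Li}. Theorems~\ref{thm:point} and \ref{thm:tc} are proved in Sections~\ref{sec:point} and \ref{sec:tc}, and in Section~\ref{sec:surf} we compute $\nu$ on surfaces. The results (P1)--(P6) that we quote from pluripotential theory are stated in the appendix.

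\section{The limiting measure}\label{sec:measure}
We write $\omega_f=\omega+dd^cf$ and $S=\max_M\Lambda_\omega\alpha$. Constants denoted by $C$ are independent of $t$. For a constant $a\geq0$ consider the equation
\begin{equation}\label{eq:w}
\dot w=-\Lambda_{\omega_w}\alpha+a(1-e^w),\qquad w_0=0.
\end{equation}
When $a=0$ we denote the solution by $\phi_t$. Then $\omega_t=\omega_{\phi_t}$ is the J-flow, and we put $u_t=\Lambda_{\omega_t}\alpha=-\dot\phi_t$.

The variation of $\Lambda_{\omega_w}\alpha$ in the direction $f$ is $-\Box f$, where in local coordinates, writing $g_{i\bar j}$ for $\omega_w$ and suppressing a factor of $2\pi$,
\[ \Box f=h^{i\bar j}f_{i\bar j},\qquad h^{i\bar j}=g^{i\bar l}\alpha_{k\bar l}g^{k\bar j}. \]
The next lemma is due to Chen~\cite{Chen04} when $a=0$.

\begin{lem}\label{lem:exist}
Equation~\eqref{eq:w} has a smooth solution for all $t\geq0$. It satisfies $-S\leq\dot w\leq0$, $\omega_w\leq Ce^{Ct}\alpha$ and $w_t\leq\phi_t+at$.
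\end{lem}
\begin{proof}
Let $u=\Lambda_{\omega_w}\alpha$. We have $(\partial_t-\Box)\dot w=-ae^w\dot w$, so the maximum principle gives $-S\leq\dot w\leq0$. Hence $w\leq0$ and $u\leq S+a$. It follows that $\omega_w\geq\alpha/(S+a)$, so $g^{i\bar j}$ and $h^{i\bar j}$ are bounded.

Let $T=\Lambda_\alpha\omega_w$, so that $\partial_tT=-\Delta_\alpha u-a\Delta_\alpha e^w$. We have $\Delta_\alpha e^w\geq e^w\Delta_\alpha w\geq-C$. In normal coordinates for $\alpha$, the terms of $\Delta_\alpha u$ that are quadratic in the first derivatives of $g$ are non-negative, so
\[ \Delta_\alpha u\geq-\sum_kh^{i\bar j}\partial_k\partial_{\bar k}g_{i\bar j}-C,\qquad \Box T\geq\sum_kh^{i\bar j}\partial_i\partial_{\bar j}g_{k\bar k}-CT. \]
The two sums agree since $g$ is K\"ahler. Therefore $(\partial_t-\Box)T\leq C(T+1)$, and $T\leq Ce^{Ct}$. On bounded time intervals the equation is thus uniformly parabolic, and it is concave in $dd^cw$. The complex Evans-Krylov estimate (see \cite{Chu}) and the Schauder estimates give existence for all time. Finally $w_t-at$ is a subsolution of the equation for $\phi_t$, so it lies below $\phi_t$.
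\end{proof}

Call a family of functions $f_t$ on $M$ \emph{tame} if there is an $A>0$ such that for all $t\geq1$
\[ |f_t|\leq At,\quad\text{and}\quad |f_t(x)-f_t(y)|\leq A\ \text{ whenever }\ d(x,y)\leq e^{-At}. \]
Since $-St\leq\phi_t\leq0$ and $|\Delta_\alpha\phi_t|\leq Ce^{Ct}$, we have $|\nabla\phi_t|\leq Ce^{Ct}$. So $\phi_t$ is tame.

The following is equivalent to the inequality $\dot u\geq-u/2t$ of Liu~\cite{Liu}. We include a short proof.

\begin{lem}\label{lem:concave}
For each $x\in M$ the function $\tau\mapsto\phi_{\tau^2}(x)$ is concave on $[0,\infty)$. Equivalently, $\sqrt t\,u_t(x)$ is non-decreasing in $t$.
\end{lem}
\begin{proof}
Let $p_0,p_1,a_0,a_1\geq0$ with $\sum p_i=\sum p_ia_i=1$, and put $f_t=\sum p_i\phi_{a_i^2t}$. The function $\xi^*A^{-1}\xi$ is jointly convex in the vector $\xi$ and the positive matrix $A$, so $a^2\Lambda_{\omega'}\alpha$ is jointly convex in $(a,\omega')$. Therefore
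\[ \Lambda_{\omega_{f_t}}\alpha\leq\sum p_ia_i^2u_{a_i^2t}=-\dot f_t. \]
Since $f_0=0$, the maximum principle gives $f_t\leq\phi_t$, which is the claim.
\end{proof}

\begin{prop}\label{prop:nu}
The measures $(u_t)_*\omega_t^n$ converge weakly to a measure $\nu$ with compact support in $(0,S]$, which does not depend on the initial metric in $[\omega]$. For every convex $\Phi:(0,\infty)\to\mathbf R$ we have
\[ \inf_{\omega'\in[\omega]}\int_M\Phi(\Lambda_{\omega'}\alpha)\,\omega'^n=\lim_{t\to\infty}\int_M\Phi(u_t)\,\omega_t^n=\int\Phi\,d\nu. \]
\end{prop}
\begin{proof}
We have $\dot u=\Box u$, so $\min u_t$ is non-decreasing and $\max u_t$ is non-increasing. Varying the identity $u\,\omega_t^n=n\alpha\wedge\omega_t^{n-1}$ gives
\begin{equation}\label{eq:box}
\Box f\,\omega_t^n=dd^cf\wedge\left(nu\,\omega_t^{n-1}-n(n-1)\alpha\wedge\omega_t^{n-2}\right).
\end{equation}
Hence $\int\Box f\,\omega_t^n=n\int f\,dd^cu\wedge\omega_t^{n-1}$, and so for any $f$ depending smoothly on $t$
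\[ \frac{d}{dt}\int_Mf\,\omega_t^n=\int_M(\partial_t-\Box)f\,\omega_t^n. \]
Let $Q$ be the non-negative bilinear form defined by $\Box(fg)=f\Box g+g\Box f+2Q(f,g)$. If $\dot\eta=\Box\eta$ and $\Phi$ is smooth, then
\begin{equation}\label{eq:mono}
\frac{d}{dt}\int_M\Phi(\eta)\,\omega_t^n=-\int_M\Phi''(\eta)Q(\eta,\eta)\,\omega_t^n.
\end{equation}
Taking $\eta=u$, we see that $I(t)=\int\Phi(u_t)\omega_t^n$ is non-increasing when $\Phi$ is convex. On a compact interval any smooth function is a difference of smooth convex ones, so the weak limit $\nu$ exists.

Given a second metric $\omega'=\omega_f$, let $\phi^r_t$ solve $\dot\phi=-\Lambda_{\omega_\phi}\alpha$ with initial value $rf$, for $r\in[0,1]$. This depends smoothly on $r$, and $\eta=\partial_r\phi^r$ satisfies $\dot\eta=\Box\eta$. Dropping $r$ from the notation, using \eqref{eq:box} and integrating by parts, we find
\[ \partial_rI=\int_M\left(-\Phi'(u)\Box\eta\,\omega_t^n+n\Phi(u)\,dd^c\eta\wedge\omega_t^{n-1}\right)=\int_M\Phi''(u)Q(u,\eta)\,\omega_t^n. \]
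By \eqref{eq:mono} applied to the function $x^2$, the integrals of $Q(u,u)\omega_t^n$ and $Q(\eta,\eta)\omega_t^n$ over $M\times[0,\infty)$ are bounded uniformly in $r$. Also $u$ stays in a fixed compact interval. So $|\partial_rI|$ is integrable over $(r,t)\in[0,1]\times[0,\infty)$, and the limits of $I(t)$ for $r=0$ and $r=1$ must agree. Thus $\nu$ is independent of the initial metric.

Running the flow from $\omega'$ now gives $\int\Phi(\Lambda_{\omega'}\alpha)\omega'^n\geq\int\Phi\,d\nu$ for smooth convex $\Phi$. General convex $\Phi$ are locally uniform limits of smooth ones.
\end{proof}

From now on $\nu$ denotes this limit, and we will show in Section~\ref{sec:optimal} that $\nu=H''$. It has mass $V$ and $\int x\,d\nu=cV$. Let $s_-$ and $s_+$ be the smallest and largest points of its support, and let
\begin{equation}\label{eq:G}
G(s)=\int(s-x)_+\,d\nu(x)=\inf_{\omega'\in[\omega]}\int_M(s-\Lambda_{\omega'}\alpha)_+\,\omega'^n.
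\end{equation}

\section{A penalized flow}\label{sec:penal}
Here we express $G$ as a supremum over singular metrics. For an $\omega$-psh function $v$ let
\[ \vol(v)=\int_M\omega_v^n,\qquad\deg(v)=n\int_M\alpha\wedge\omega_v^{n-1}, \]
where all products are non-pluripolar. We set both to be zero if $v\equiv-\infty$. By (P1) they are non-decreasing in $v$, and are unchanged if $v$ is modified by a bounded amount.

\begin{lem}\label{lem:lower}
For all $s$ and all $\omega$-psh $v$ we have $s\vol(v)-\deg(v)\leq G(s)$.
\end{lem}
\begin{proof}
Let $v^\tau$ be the largest $\omega$-psh function below $\min(0,v+\tau)$, and let $K_\tau=\{v^\tau=0\}$. By Lemma~\ref{lem:contact} in the appendix, $\int_{K_\tau}\omega^n\to\vol(v)$ as $\tau\to\infty$. Applying (P3) to the forms $\omega+\epsilon\alpha$ and comparing the coefficients of $\epsilon$, we see that $\alpha\wedge\omega_{v^\tau}^{n-1}=\alpha\wedge\omega^{n-1}$ on $K_\tau$. Since $v^\tau-v$ is bounded, it follows that $\deg(v)\geq\int_{K_\tau}\Lambda_\omega\alpha\,\omega^n$. Therefore
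\[ s\vol(v)-\deg(v)\leq\liminf_{\tau\to\infty}\int_{K_\tau}(s-\Lambda_\omega\alpha)\,\omega^n\leq\int_M(s-\Lambda_\omega\alpha)_+\,\omega^n. \]
The left hand side depends only on the current $\omega_v$, so we may replace $\omega$ by any $\omega'\in[\omega]$ and use \eqref{eq:G}.
\end{proof}

To obtain equality we use \eqref{eq:w} with $a=s$. The exponential term is a soft form of the constraint $w\leq0$, as in Berman's approximation of envelopes~\cite{Ber19}.

\begin{prop}\label{prop:max}
For each $s>s_-$ there is an $\omega$-psh function $\psi$ such that $s\vol(\psi)-\deg(\psi)=G(s)$, and $\psi\leq\phi_t+st$ for all $t\geq0$.
\end{prop}
\begin{proof}
Let $w_t$ solve \eqref{eq:w} with $a=s$. It decreases to a limit $\psi$, and $\psi\leq\phi_t+st$ by Lemma~\ref{lem:exist}. The equation says that
\begin{equation}\label{eq:weq}
s\,\omega_w^n-n\alpha\wedge\omega_w^{n-1}=(se^w+\dot w)\,\omega_w^n.
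\end{equation}
Since $\dot w\leq0$, we have $(s-\Lambda_{\omega_w}\alpha)_+\leq se^w$, so by \eqref{eq:G}
\begin{equation}\label{eq:Gw}
0<G(s)\leq s\int_Me^{w_t}\omega_{w_t}^n\quad\text{for all }t.
\end{equation}
In particular $\sup w_t$ is bounded below, and $\psi$ is $\omega$-psh.

We claim that for $\delta>0$ and $0\leq p\leq n$
\begin{equation}\label{eq:conv}
\lim_{t\to\infty}\int_Me^{\delta w_t}\omega_{w_t}^p\wedge\alpha^{n-p}=\int_Me^{\delta\psi}\omega_\psi^p\wedge\alpha^{n-p}.
\end{equation}
Indeed, replacing the weight $e^{\delta x}$ by $(e^{\delta x}-e^{-\delta k})_+$ changes both sides by at most $Ce^{-\delta k}$. With the new weight, locality in the plurifine topology allows us to replace $w_t$ and $\psi$ by $\max(w_t,-k)$ and $\max(\psi,-k)$. The Bedford-Taylor theorem on decreasing sequences~\cite{BT} then applies, and \eqref{eq:conv} follows by letting $k\to\infty$.

Next fix $\delta\in(0,1]$, put $\delta'=\delta/(n+1)$, and let $f=(e^{\delta'w}-1)/\delta'$. Then $\omega_f\geq e^{\delta'w}\omega_w$. The Monge-Amp\`ere energy $E$ (see (P5)) therefore satisfies
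\[ \frac{d}{dt}E(f)=\int_Me^{\delta'w}\dot w\,\omega_f^n\leq\int_Me^{\delta w}\dot w\,\omega_w^n\leq0. \]
As $f\geq-1/\delta'$, the energy $E(f)$ is bounded below, and so $\int e^{\delta w}\dot w\,\omega_w^n\to0$ along some sequence $t\to\infty$. Multiplying \eqref{eq:weq} by $e^{\delta w}$, integrating, and using \eqref{eq:conv} along this sequence, we get
\[ \int_Me^{\delta\psi}\left(s\,\omega_\psi^n-n\alpha\wedge\omega_\psi^{n-1}\right)=s\int_Me^{(1+\delta)\psi}\omega_\psi^n. \]
The measures here do not charge $\{\psi=-\infty\}$, so letting $\delta\to0$ gives
\[ s\vol(\psi)-\deg(\psi)=s\int_Me^\psi\omega_\psi^n. \]
This is at least $G(s)$ by \eqref{eq:Gw} and \eqref{eq:conv}, and at most $G(s)$ by Lemma~\ref{lem:lower}.
\end{proof}

\section{The optimal destabilizer}\label{sec:optimal}
We now define a single family of maximizers directly from the J-flow. Let
\[ \Psi_s=\sup\{v\ :\ v\text{ is $\omega$-psh, and }v\leq\phi_t+st\text{ for all }t\geq0\}. \]
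Since the $\phi_t$ are continuous, $\Psi_s$ is either identically $-\infty$, or it is itself one of the competitors. It is non-positive, non-decreasing and concave in $s$, and $\Psi_s=0$ for $s\geq S$.

In fact $\Psi_{1/r}$ is even concave in $r>0$. To see this let $r=\sum p_ir_i$ be a convex combination, and for $\tau\geq0$ put $\tau_i=\tau r_i/r$. Then $\sum p_i\tau_i=\tau$, so Lemma~\ref{lem:concave} gives
\[ \sum p_i\Psi_{1/r_i}\leq\sum p_i\left(\phi_{\tau_i^2}+\tau_i^2/r_i\right)\leq\phi_{\tau^2}+\tau^2/r. \]
By (P1) and (P2) it follows that $\vol(\Psi_s)^{1/n}$ is a concave function of $1/s$ for $s>s_-$, where we know from Proposition~\ref{prop:max} that $\Psi_s\not\equiv-\infty$.

Let $\ell_t$ be the upper semicontinuous regularization of $\sup_s(\Psi_s-st)$. It is $\omega$-psh, and $-St\leq\ell_t\leq\phi_t\leq0$. The next lemma is one half of the usual formula for the slope of the energy along the ray of a test curve~\cite{RWN}.

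\begin{lem}\label{lem:energy}
Let $\theta=\omega+\epsilon\alpha$ with $\epsilon\geq0$, and write $E_\theta$ and $\vol_\theta$ for the energy and the volume of $\theta$-psh functions. Then
\[ \liminf_{t\to\infty}\frac{E_\theta(\ell_t)}{t}\geq\int_0^S\left(\vol_\theta(\Psi_s)-[\theta]^n\right)ds. \]
\end{lem}
\begin{proof}
Fix $t$, and let $P_\tau$ be the largest $\theta$-psh function below $\min(0,\ell_t+\tau)$. Then $P_0=\ell_t$ and $P_{St}=0$. For $\tau'>\tau$ we have $0\leq P_{\tau'}-P_\tau\leq\tau'-\tau$, and this difference vanishes on $\{P_\tau=0\}$. By (P5) and (P3),
\[ 0\leq E_\theta(P_{\tau'})-E_\theta(P_\tau)\leq(\tau'-\tau)\Big([\theta]^n-\int_{\{P_\tau=0\}}\theta^n\Big). \]
Writing $m_t(s)=\int_{\{P_{st}=0\}}\theta^n$, we obtain $E_\theta(\ell_t)\geq t\int_0^S(m_t(s)-[\theta]^n)\,ds$. If $s'<s$, then $\ell_t+st\geq\Psi_{s'}+(s-s')t$, so by Lemma~\ref{lem:contact} we have $\liminf_tm_t(s)\geq\vol_\theta(\Psi_{s'})$. As $\vol_\theta(\Psi_s)$ is monotone in $s$, the result follows from Fatou's lemma.
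\end{proof}

\begin{prop}\label{prop:Psi}
For $s<s_-$ we have $\Psi_s\equiv-\infty$. For $s>s_-$ we have
\[ \vol(\Psi_s)=\int_{(0,s]}d\nu,\qquad\deg(\Psi_s)=\int_{(0,s]}x\,d\nu(x), \]
and these are continuous in $s$. In addition $E(\phi_t)-E(\ell_t)=o(t)$.
\end{prop}
\begin{proof}
Denote the two integrals by $m(s)$ and $d(s)$, so that $G(s)=sm(s)-d(s)$, and $G'=m$ almost everywhere. For $s>s_-$ let $\psi$ be given by Proposition~\ref{prop:max}. By Lemma~\ref{lem:lower} the affine function $s'\mapsto s'\vol(\psi)-\deg(\psi)$ lies below $G$ and touches it at $s$. Since $\psi\leq\Psi_s$, we get $\vol(\Psi_s)\geq m(s)$ for almost every $s$.

With $\theta=\omega+\epsilon\alpha$ we have
\[ \frac{d}{dt}E_\theta(\phi_t)=-\int_Mu_t(\omega_t+\epsilon\alpha)^n\leq-\int_Mu_t(1+\epsilon u_t)\,\omega_t^n. \]
Also $\vol_\theta\geq\vol+\epsilon\deg$, and $[\theta]^n=\int(1+\epsilon x)\,d\nu+O(\epsilon^2)$. Since $\ell_t\leq\phi_t$, Lemma~\ref{lem:energy} implies
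\begin{align*}
\int_0^S\big(\vol(\Psi_s)+\epsilon\deg(\Psi_s)\big)\,ds&\leq\int(S-x)(1+\epsilon x)\,d\nu+O(\epsilon^2)\\
&=\int_0^S\big(m(s)+\epsilon d(s)\big)\,ds+O(\epsilon^2).
\end{align*}
Taking $\epsilon=0$ shows that $\vol(\Psi_s)=m(s)$ almost everywhere. The terms of order $\epsilon$ then give $\int_0^S\deg(\Psi_s)\,ds\leq\int_0^Sd(s)\,ds$. On the other hand Lemma~\ref{lem:lower} gives $\deg(\Psi_s)\geq sm(s)-G(s)=d(s)$ almost everywhere, so equality holds almost everywhere here too.

For $s>s_-$ the function $\vol(\Psi_s)$ is continuous, by the concavity noted above. So $\nu$ has no atoms in $(s_-,\infty)$, and by monotonicity both formulas hold for all $s>s_-$.

If $\Psi_s\not\equiv-\infty$ for some $s<s_-$, then for each $s'\in(s,s_-)$ concavity and $\Psi_S=0$ give $\Psi_{s'}\geq(1-p)\Psi_s$ for some $p\in(0,1)$. Then $\vol(\Psi_{s'})\geq p^nV$, contradicting $m(s')=0$. Finally $E(\phi_t)=-cVt$, while Lemma~\ref{lem:energy} with $\epsilon=0$ now reads $\liminf E(\ell_t)/t\geq\int_0^S(m(s)-V)\,ds=-cV$.
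\end{proof}

\begin{lem}\label{lem:sandwich}
For $s>s_-$ and $\epsilon>0$ there is an $\omega$-psh function $v$ with analytic singularities such that $\Psi_s-C\leq v\leq\Psi_{s+\epsilon}+C$.
\end{lem}
\begin{proof}
Since $\phi_t$ is tame, there is a large $A$ such that for $t\geq1$ and all $x$
\begin{equation}\label{eq:ball}
\sup_{B(x,e^{-At})}\Psi_s\leq\phi_t(x)+st+A.
\end{equation}
Let $\psi_k$ be the approximations of $\Psi_s$ in (P6), and let $v=\psi_k/(1+\epsilon_k)$. This is $\omega$-psh, and $v\geq\Psi_s-C$ because $\Psi_s\leq0$. Using (P6) with $r=e^{-At}$, together with $\phi_t\geq-St$, we get
\[ v\leq\phi_t+\left(s+C_0A/k+\epsilon_kS\right)t+C \]
for $t\geq1$. After increasing $C$ this holds for all $t\geq0$. For large $k$ we conclude that $v-C\leq\Psi_{s+\epsilon}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AB}]
We first show that $H=G$. Let $\beta=\pi^*[\omega]-[D]$ be as in \eqref{eq:H}. There is an effective $D_0$ for which $\pi^*[\omega]-[D_0]$ is K\"ahler, so by taking convex combinations it is enough to consider $\beta$ containing a K\"ahler form $\theta$. Then $\pi_*(\theta+[D])=\omega_v$ for an $\omega$-psh function $v$, with
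\begin{equation}\label{eq:beta}
\vol(v)=\beta^n,\qquad\deg(v)=n\pi^*[\alpha]\cdot\beta^{n-1}.
\end{equation}
Lemma~\ref{lem:lower} gives $H\leq G$, and in particular $H=G=0$ for $s\leq s_-$.

For $s>s_-$ let $v$ be as in Lemma~\ref{lem:sandwich}. On a log resolution of its singularities we have $\pi^*\omega_v=\theta+[D]$, where $D$ is effective and $\theta$ is a positive current with bounded local potentials. The class $\beta=[\theta]$ is nef and \eqref{eq:beta} holds. Therefore
\[ H(s)\geq s\vol(\Psi_s)-\deg(\Psi_{s+\epsilon}), \]
which tends to $G(s)$ as $\epsilon\to0$, by Proposition~\ref{prop:Psi}. Thus $H=G$, $\nu=H''$ and $s_-=\zeta$. The convergence and the formula for the infimum now follow from Proposition~\ref{prop:nu}.

We have seen that $\nu([\zeta,s])^{1/n}=\vol(\Psi_s)^{1/n}$ is concave in $1/s$. Being non-decreasing in $s$, it is also concave in $s$, so the support of $\nu$ is an interval. Finally for $s>\zeta$ we have by (P2)
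\[ s\vol(\Psi_s)\geq\deg(\Psi_s)\geq n([\alpha]^n)^{1/n}\vol(\Psi_s)^{1-1/n}, \]
and letting $s\to\zeta$ gives the bound for $\nu(\{\zeta\})$.
\end{proof}

\section{Asymptotics of the flow}\label{sec:point}
In this section we show that $\phi_t$ is determined by the $\Psi_s$ up to a uniform error $o(t)$, and we deduce Theorem~\ref{thm:point}.

Note first that if $v_1,\ldots,v_N$ have analytic singularities and $\max_jv_j$ is bounded, then for any real $s_j$ the family $\rho_t=\max_j(v_j-s_jt)$ is tame. Indeed, for suitable $a_j>0$ the function $e^{v_j/a_j}$ is locally comparable to a Lipschitz function. So $v_j(y)\leq\max(v_j(x),a_j\log d(x,y))+C$, while $\rho_t\geq-Ct$ for $t\geq1$.

By an \emph{$\epsilon$-approximation} we mean numbers $\zeta=s_0<s_1<\ldots<s_N$ with $s_j-s_{j-1}\leq\epsilon$ and $s_N>S$, together with $\omega$-psh functions $v_1,\ldots,v_N$ with analytic singularities such that
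\[ \Psi_{s_j}-C\leq v_j\leq\Psi_{s_j+\epsilon}+C. \]
These exist by Lemma~\ref{lem:sandwich}.

\begin{prop}\label{prop:uniform}
Given an $\epsilon$-approximation, let $\rho_t=\max_{j\geq1}(v_j-s_jt)$. Then $\sup_M|\phi_t-\rho_t|\leq3\epsilon t$ for all large $t$.
\end{prop}
\begin{proof}
By the definition of $\Psi_s$ we have $\rho_t\leq\phi_t+\epsilon t+C$. Since $\Psi_s$ is monotone in $s$, is $-\infty$ for $s<\zeta$, and vanishes for $s\geq S$, we also have $\ell_t\leq\rho_t+\epsilon t+C$.

Suppose that for arbitrarily large $t$ we have $\phi_t>\rho_t+3\epsilon t$ at some point. Both families are tame, so for a fixed $A$ and such $t$ the set $\{\phi_t>\ell_t+\epsilon t\}$ contains a ball of radius $e^{-At}$. However by (P5) and Proposition~\ref{prop:Psi}
\[ \int_M(\phi_t-\ell_t)\,\omega_{\ell_t}^n\leq(n+1)\big(E(\phi_t)-E(\ell_t)\big)=o(t). \]
This contradicts Lemma~\ref{lem:ball} in the appendix.
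\end{proof}

We will also need a characterization of the flow up to $o(t)$. Let $J$ be the functional with $J(0)=0$ and variation $\delta J(f)=\int\delta f\,(\Lambda_{\omega_f}\alpha-c)\,\omega_f^n$. It is invariant under adding constants, and $|J(f)-J(g)|\leq2cV\sup|f-g|$. Let $d_2$ be the Mabuchi distance, defined using the norms of $L^2(\omega_f^n)$. We use the following known facts.

The completion $\mathcal E^2$ of the space of K\"ahler potentials is a CAT(0) space containing the bounded $\omega$-psh functions, and
\begin{equation}\label{eq:d2}
C^{-1}\int_M|f-g|\,(\omega_f^n+\omega_g^n)\leq d_2(f,g)\leq V^{1/2}\sup_M|f-g|
\end{equation}
(see \cite{CC,Dar15,Dar17}). The functional $J$ is continuous on $\mathcal E^2$ and convex along geodesics \cite{Chen04,BDL}. In particular for a smooth K\"ahler potential $f$ and any $g\in\mathcal E^2$,
\begin{equation}\label{eq:slope}
J(g)\geq J(f)-\Vert\Lambda_{\omega_f}\alpha-c\Vert_{L^2}\,d_2(f,g).
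\end{equation}

Let $B_t=\Vert u_t-c\Vert_{L^2(\omega_t^n)}$, which decreases to $B=(\int(x-c)^2d\nu)^{1/2}$. The path $\phi_t+ct$ has speed $B_t$, and $\frac{d}{dt}J(\phi_t)=-B_t^2$. So $y_t=\phi_t+ct$ satisfies
\begin{equation}\label{eq:opt}
d_2(0,y_t)\leq Bt+o(t),\qquad J(y_t)\leq-B^2t+o(t).
\end{equation}

\begin{prop}\label{prop:unique}
If $y_t$ is any tame family of $\omega$-psh functions satisfying \eqref{eq:opt}, then $\sup_M|y_t-\phi_t-ct|=o(t)$.
\end{prop}
\begin{proof}
We begin with the midpoint argument for the uniqueness of optimal rays, as in Xia~\cite{Xia}. Let $z_t\in\mathcal E^2$ be the midpoint of $y_t$ and $\phi_t+ct$. By convexity $J(z_t)\leq-B^2t+o(t)$. Using \eqref{eq:slope} with $f=\phi_T$ for fixed $T$ gives $B_Td_2(0,z_t)\geq B^2t-o(t)$. Letting $T\to\infty$ we get $\liminf d_2(0,z_t)/t\geq B$. By the CAT(0) inequality
\[ d_2(y_t,\phi_t+ct)^2\leq2d_2(0,y_t)^2+2d_2(0,\phi_t+ct)^2-4d_2(0,z_t)^2\leq o(t^2). \]
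By \eqref{eq:d2}, Lemma~\ref{lem:ball} applies to these two families in either order. Since they are both tame, their difference is $o(t)$ uniformly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:point}]
Take an $\epsilon$-approximation, and let
\[ \lambda_\epsilon(x)=\min\{s_j\ :\ j\geq1,\ v_j(x)>-\infty\}, \]
so that $\rho_t(x)/t\to-\lambda_\epsilon(x)$. Since $\epsilon$ is arbitrary, Proposition~\ref{prop:uniform} shows that $-\phi_t(x)/t$ has a limit $\lambda(x)\geq\zeta$, and that $|\lambda-\lambda_\epsilon|\leq3\epsilon$. The concave functions $\tau\mapsto\phi_{T\tau^2}(x)/T$ converge to $-\lambda(x)\tau^2$ as $T\to\infty$, so their derivatives at $\tau=1$ converge as well. This says that $u_T(x)\to\lambda(x)$.

The set $\{\lambda\geq s\}$ is the intersection over all $\epsilon$ of the analytic sets $\{\lambda_\epsilon\geq s-3\epsilon\}$, so it is analytic. If $s>\zeta+4\epsilon$, then it is contained in $\{v_1=-\infty\}$, so it is a proper subset.

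If $s_j>s_+$, then $\vol(v_j)=V$. A potential with full mass has zero Lelong numbers~\cite{GZ}, so $v_j$ is bounded. Up to a bounded error we may therefore discard from $\rho_t$ the terms with $s_j>s_++\epsilon$. Letting $\epsilon\to0$ in Proposition~\ref{prop:uniform}, we find that for fixed $\eta>0$
\[ \zeta\eta t-o(t)\leq\int_t^{(1+\eta)t}u_{t'}(x)\,dt'\leq s_+\eta t+o(t), \]
uniformly in $x$. By Lemma~\ref{lem:concave} the integrand lies between $(1+\eta)^{-1/2}u_t(x)$ and $(1+\eta)^{1/2}u_{(1+\eta)t}(x)$. As $\eta$ is arbitrary, $\lim\min u_t\geq\zeta$ and $\lim\max u_t\leq s_+$. The opposite inequalities hold since $(u_t)_*\omega_t^n\to\nu$.

It follows that $\lambda\leq s_+$. The function $\lambda$ is upper semicontinuous, so it has a maximum $\lambda_{\max}$. The maximum of those $v_j$ with $s_j\leq\lambda_{\max}+3\epsilon$ is finite everywhere, and hence it is bounded. So $\Psi_{\lambda_{\max}+4\epsilon}$ is bounded and has volume $V$. Letting $\epsilon\to0$ gives $\lambda_{\max}=s_+$.

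Next we show that $s_+=\mu$. Restricting the metrics to a subvariety $Y$ decreases the trace, so $c_Y\leq\max u_t$, and hence $\mu\leq s_+$. Conversely let $s>\mu$. By Song~\cite[Theorem 1.1]{Song} there is a metric $\omega'\in[\omega]$ with $s\omega'^{n-1}-(n-1)\alpha\wedge\omega'^{n-2}>0$. Given this, G.~Chen~\cite[Theorem 1.14]{GChen} provides a metric $\omega''\in[\omega]$ solving $\Lambda_{\omega''}\alpha+b\,\alpha^n/\omega''^n=s$, where $b=(s-c)V/[\alpha]^n>0$. Starting the flow from $\omega''$ gives $s_+\leq s$.

Finally, changing the initial metric changes $\phi_t$ by a bounded amount, by the maximum principle, so it does not affect $\lambda$. Replacing $\alpha$ by a K\"ahler form $\alpha+dd^cf$ does not change $B$, by Theorem~\ref{thm:AB}, and it changes $J(g)$ by the bounded quantity $\int f(\omega_g^n-\omega^n)$. Proposition~\ref{prop:unique} then shows that the two flows differ by $o(t)$, so they have the same $\lambda$.
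\end{proof}

\section{Test-configurations}\label{sec:tc}
Suppose now that $\omega\in c_1(L)$ and $\alpha\in c_1(K)$, and fix a metric on $L$ with curvature $\omega$. As in \cite{LS15}, a test-configuration $\chi$ is given by an embedding of $M$ using a basis $\sigma_i$ of $H^0(M,L^k)$, together with a diagonal one-parameter subgroup with weights $A_i\in\mathbf Z$. It defines the path of K\"ahler potentials
\[ \rho^\chi_t=\frac1k\log\sum_ie^{-A_it}|\sigma_i|^2. \]
Since our volume form is $\omega^n$ rather than $\omega^n/n!$, we multiply the quantities $F_\alpha(\chi)$ and $\Vert\chi\Vert^2$ of \cite{LS15} by $n!$. This rescales both sides of \eqref{eq:LS} by the same factor. The computation of $F_\alpha$ as a limit of integrals in \cite[Section 2]{LS15} then says that
\begin{equation}\label{eq:F}
F_\alpha(\chi)=\lim_{t\to\infty}\frac{J(\rho^\chi_t)}{t}.
\end{equation}

Let $\DH$ be the Duistermaat-Heckman measure of $\chi$, that is, the limiting distribution of the rescaled weights on the central fiber, normalized to have mass $V$. Define
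\[ \Vert\chi\Vert_q=\inf_{a\in\mathbf R}\Big(\int|y-a|^q\,d\DH(y)\Big)^{1/q}, \]
so that $\Vert\chi\Vert_2=\Vert\chi\Vert$. Normalizing the total space of $\chi$ does not change $\DH$, by \cite[Theorem 3.14]{BHJ}. We need two further facts.

First, from any smooth K\"ahler potential $f$ there is a $C^{1,1}$ geodesic ray $\gamma_t$ such that $\gamma_t-\rho^\chi_t$ is bounded \cite{PS,Ber16,CTW}, and by Hisamoto~\cite{His16} we have $(\dot\gamma_0)_*\omega_f^n=\DH$. In particular, if $b$ is the barycenter of $\DH$, then
\begin{equation}\label{eq:norm}
E(\rho^\chi_t)=bVt+O(1),\qquad d_2(0,\rho^\chi_t-bt)=\Vert\chi\Vert t+O(1).
\end{equation}
Second, $\DH([y,\infty))^{1/n}$ is concave in $y$, for $y$ less than the maximum of the support \cite[Section 5]{BHJ}.

\begin{proof}[Proof of Theorem~\ref{thm:tc}\textup{(a)}]
By Proposition~\ref{prop:nu}, both the infimum in \eqref{eq:LS} and the limit along the flow are equal to $B$. From \eqref{eq:slope}, \eqref{eq:F} and \eqref{eq:norm} we recover the inequality $-F_\alpha(\chi)\leq B\Vert\chi\Vert$.

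If $B=0$, let $\chi$ be the deformation to the normal cone of a point, with small parameter $\kappa$. Then $F_\alpha(\chi)=O(\kappa^{n+1})$ by \cite[Section 3]{LS15}. The measure $\DH$ consists of an atom at $0$ together with the density $n(y+\kappa)^{n-1}$ on $[-\kappa,0]$, so $\Vert\chi\Vert^2\geq C^{-1}\kappa^{n+2}$. Letting $\kappa\to0$ shows that the supremum is zero.

Suppose that $B>0$. Fix $\epsilon>0$, and choose rational $s_1,\ldots,s_N$ as in the definition of an $\epsilon$-approximation. By the Ohsawa-Takegoshi theorem there is a $k_0$ with the following property (see \cite[Chapter 13]{Dem12}). For every $\omega$-psh $\psi$, every $k>k_0$ and every $x$ with $\psi(x)>-\infty$, there is a section $\sigma\in H^0(M,L^k)$ such that
\[ |\sigma(x)|^2=e^{(k-k_0)\psi(x)},\qquad\int_M|\sigma|^2e^{-(k-k_0)\psi}\omega^n\leq C, \]
with $C$ independent of $x$. Take $k$ large, with all $ks_j$ integers, and let
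\[ W_j=\Big\{\sigma\in H^0(M,L^k)\ :\ \int_M|\sigma|^2e^{-(k-k_0)\Psi_{s_j}}\omega^n<\infty\Big\}. \]
Then $W_1\subset\ldots\subset W_N=H^0(M,L^k)$. Choose a basis $\sigma_i$ adapted to this flag, and put $v_j=\frac1k\log\sum_{\sigma_i\in W_j}|\sigma_i|^2$. The property above gives $v_j\geq\Psi_{s_j}-C$. The mean value inequality on balls of radius $e^{-At}$, together with \eqref{eq:ball} and $\phi_t\geq-St$, gives
\[ v_j\leq\phi_t+\Big(s_j+\frac{k_0S+2nA}{k}\Big)t+C. \]
So for large $k$ the $v_j$ form an $\epsilon$-approximation.

Let $\chi$ be the test-configuration with weights $A_i=\min\{ks_j:\sigma_i\in W_j\}$. Then $\rho^\chi_t-\max_j(v_j-s_jt)$ is bounded for $t\geq0$, so by Proposition~\ref{prop:uniform}
\[ \sup_M|\rho^\chi_t-\phi_t|\leq3\epsilon t+C. \]
Comparing the energies gives $|b+c|\leq3\epsilon$. It now follows from \eqref{eq:d2}, \eqref{eq:opt}, \eqref{eq:F} and \eqref{eq:norm} that
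\[ -F_\alpha(\chi)\geq B^2-6cV\epsilon,\qquad\Vert\chi\Vert\leq B+6V^{1/2}\epsilon. \]
For small $\epsilon$ we have $F_\alpha(\chi)<0$, and hence $\Vert\chi\Vert>0$. Letting $\epsilon\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tc}\textup{(b)}]
Suppose that $-F_\alpha(\chi)=B\Vert\chi\Vert>0$, and let $a=B/\Vert\chi\Vert$. The family $y_t=\rho^\chi_{at}-bat$ is tame, and it satisfies \eqref{eq:opt}. By Proposition~\ref{prop:unique}
\[ \phi_t=\max_i\Big(\frac1k\log|\sigma_i|^2-\lambda_it\Big)+o(t) \]
uniformly on $M$, where $\lambda_i=aA_i/k+ab+c$. Let $Z$ be the common zero set of those $\sigma_i$ for which $\lambda_i$ is minimal. If $Z$ were empty, then $\rho^\chi_t$ would differ from a linear function of $t$ by a bounded amount, and \eqref{eq:norm} would give $\Vert\chi\Vert=0$. So we can choose a holomorphic disk $\iota$ in $M$ with $\iota(0)\in Z$, whose image is not contained in $Z$. Let $o_i\in[0,\infty]$ be the order of vanishing of $\sigma_i\circ\iota$ at $0$. For $t>0$ we have
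\[ \lim_{T\to\infty}\frac1T\phi_{Tt}\big(\iota(e^{-T})\big)=g(t):=\max_i\Big(-\frac{2o_i}{k}-\lambda_it\Big). \]
The function $g$ is convex and piecewise linear. For large $t$ its slope is $-\min\lambda_i$. For small $t$ the maximum is achieved by an index with $o_i=0$, so the slope is strictly smaller. Thus $g$ has a convex corner at some $t>0$. This is impossible, since $g(\tau^2)$ is concave in $\tau$ by Lemma~\ref{lem:concave}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tc}\textup{(c)}]
Let $X:(0,V)\to\mathbf R$ be the non-decreasing function with distribution $\nu$. By Theorem~\ref{thm:AB} the infimum in (c) is $\Vert X-c\Vert_{L^p}$. Given $\chi$, let $X_\chi$ be the non-decreasing function such that $-X_\chi$ has distribution $\DH$. Using the ray $\gamma_t$ starting from $\phi_T$ and the convexity of $J$, we have
\[ -F_\alpha(\chi)\leq\int_M(-\dot\gamma_0)(u_T-c)\,\omega_T^n. \]
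Applying the Hardy-Littlewood rearrangement inequality and letting $T\to\infty$, we get
\[ -F_\alpha(\chi)\leq\int_0^VX_\chi\,(X-c). \]
The right hand side is unchanged if we add a constant to $X_\chi$.

Let $\mathcal C\subset L^q(0,V)$ be the closed convex cone of functions $Y$ such that $Y(r^n)$ is convex in $r$. The concavity properties of $\DH$ and $\nu$ say that $X_\chi$ and $X$ lie in $\mathcal C$. The supremum in (c) is therefore at most the supremum of $\int Y(X-c)$ over $Y\in\mathcal C$ with $\Vert Y\Vert_{L^q}\leq1$, and the latter is attained by weak compactness. If it were equal to $\Vert X-c\Vert_{L^p}$, then the equality case of H\"older's inequality would give $|X-c|^{p-2}(X-c)\in\mathcal C$.

Since $B>0$, the convex function $g(r)=X(r^n)-c$ passes from negative to positive values at an interior point $r_0$. A convex function that does this has a finite and positive left derivative at $r_0$. But then the left derivative of $|g|^{p-2}g$ at $r_0$ is zero if $p>2$, and infinite if $p<2$. So $|g|^{p-2}g$ is not convex, and the inequality in (c) is strict.
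\end{proof}

\section{Example - surfaces}\label{sec:surf}
When $n=2$ the function $H$ can be computed from the Zariski decomposition, by the argument that Datar-Mete-Song~\cite{DMS} used to find $\zeta$. In this section $\omega$ and $\alpha$ stand for their classes, and $\mathrm{Vol}$ is the volume of a $(1,1)$-class.

\begin{prop}
If $n=2$, then $H(s)=s^{-1}\left(\mathrm{Vol}(s\omega-\alpha)-\alpha^2\right)_+$ for $s>0$.
\end{prop}
\begin{proof}
For $\beta$ as in \eqref{eq:H} let $\gamma=s\beta-\pi^*\alpha$, so that $s\beta^2-2\pi^*\alpha\cdot\beta=(\gamma^2-\alpha^2)/s$. If this is positive, then $\gamma^2>0$ and $\gamma\cdot\beta>0$, so $\gamma$ is big. Since $\pi^*(s\omega-\alpha)-\gamma$ is effective, we have $\gamma^2\leq\mathrm{Vol}(\gamma)\leq\mathrm{Vol}(s\omega-\alpha)$. Conversely, if $s\omega-\alpha$ is big with Zariski decomposition $P+N$, then $\beta=\omega-N/s=(P+\alpha)/s$ is K\"ahler, and for this class $\gamma^2=P^2=\mathrm{Vol}(s\omega-\alpha)$.
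\end{proof}

For instance, suppose that for $\zeta<s<\mu$ the divisor $N$ is supported on a single irreducible curve $Y$. Then $\mu=c_Y$, and in this range
\[ H(s)=(s-c)V+\frac{(\alpha\cdot Y-s\,\omega\cdot Y)^2}{|Y^2|\,s}. \]
So $\nu$ consists of an atom at $\zeta$, together with the density $2(\alpha\cdot Y)^2|Y^2|^{-1}s^{-3}$ on $(\zeta,\mu)$.

\section{Appendix: results from pluripotential theory}
Let $\theta$ be a K\"ahler form on $M$, and write $\theta_v=\theta+dd^cv$. Products of positive currents are the non-pluripolar products of \cite{BEGZ}, which are multilinear and local in the plurifine topology. A function has analytic singularities if it is locally of the form $a\log\sum|f_i|^2+O(1)$, with a fixed $a>0$ and finitely many holomorphic $f_i$. We have used the following results.
\begin{enumerate}
\item[(P1)] The total mass of a product of $n$ closed positive $(1,1)$-currents does not decrease when they are replaced by less singular currents in the same classes (\cite{WN}, \cite[Theorem 1.1]{DDL18}).
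\item[(P2)] For closed positive $(1,1)$-currents $T_i$ we have $\int T_1\wedge\ldots\wedge T_n\geq\prod_i(\int T_i^n)^{1/n}$ (\cite{DDL21}). In particular $\vol(v)^{1/n}$ is concave in $v$.
\item[(P3)] If $v\leq0$ is $\theta$-psh, then $\theta_v^n=\theta^n$ as measures on $\{v=0\}$ (\cite{DT}).
\item[(P4)] If $P\not\equiv-\infty$ is the largest $\theta$-psh function below two $\theta$-psh functions $v$ and $v'$, then $\theta_P^n\leq\mathbf 1_{\{P=v\}}\theta_v^n+\mathbf 1_{\{P=v'\}}\theta_{v'}^n$ (\cite[Lemma 3.7]{DDL18}).
\item[(P5)] The energy $E_\theta$, with $E_\theta(0)=0$ and variation $\theta_f^n$ at $f$, is non-decreasing on bounded $\theta$-psh functions. For $f\geq g$ it satisfies (\cite{BEGZ})
\[ \frac1{n+1}\int_M(f-g)\,\theta_g^n\leq E_\theta(f)-E_\theta(g)\leq\int_M(f-g)\,\theta_g^n. \]
We write $E=E_\omega$.
\item[(P6)] For any $\omega$-psh function $\psi$ there are functions $\psi_k$ with analytic singularities, and $\epsilon_k\to0$, such that $\omega_{\psi_k}\geq-\epsilon_k\omega$ and
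\[ \psi(x)-C_0\leq\psi_k(x)\leq\sup_{B(x,r)}\psi+C_0\Big(\frac{|\log r|}{k}+1\Big) \]
for all $x$ and all small $r$, where $C_0$ is independent of $k,x,r$ (\cite[Proposition 3.7]{Dem92}).
\end{enumerate}

We end with two lemmas. The first is standard, and the second is a simple case of Ko\l odziej's capacity method~\cite{Kol}.

\begin{lem}\label{lem:contact}
Let $v$ be $\theta$-psh, and let $v^\tau$ be the largest $\theta$-psh function below $\min(0,v+\tau)$. Then $\int_{\{v^\tau=0\}}\theta^n\to\int_M\theta_v^n$ as $\tau\to\infty$.
\end{lem}
\begin{proof}
The difference $v^\tau-v$ is bounded, so by (P1) the measure $\theta_{v^\tau}^n$ has the same total mass as $\theta_v^n$. By (P3) and (P4)
\[ \int_{\{v^\tau=0\}}\theta^n\leq\int_M\theta_v^n\leq\int_{\{v^\tau=0\}}\theta^n+\int_{\{v\leq-\tau\}}\theta_v^n, \]
and the last term tends to zero.
\end{proof}

\begin{lem}\label{lem:ball}
Let $f_t$ and $g_t$ be bounded $\omega$-psh functions for $t\geq1$, with $|f_t|\leq Ct$ and $\int(f_t-g_t)_+\,\omega_{g_t}^n=o(t)$. Then for any $A,\delta>0$ and all large $t$, the set $\{f_t>g_t+\delta t\}$ contains no ball of radius $e^{-At}$.
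\end{lem}
\begin{proof}
Suppose that it contains such a ball $U$, and take coordinates $z$ centered at the center of $U$. Multiplying $\log(|z|^2+e^{-2At})$ by a fixed cutoff function and a small constant, we obtain an $\omega$-psh function $\Gamma$ with $|\Gamma|\leq Ct$ and $\int_U\omega_\Gamma^n\geq C^{-1}$. Choose $\eta\in(0,1)$, independent of $t$, such that $\eta(|f_t|+|\Gamma|)\leq\delta t/4$, and let
\[ h=(1-\eta)f_t+\eta\Gamma-\delta t/2. \]
Then $U\subset\{g_t<h\}\subset\{f_t-g_t>\delta t/4\}$. The comparison principle gives
\[ C^{-1}\eta^n\leq\int_{\{g_t<h\}}\omega_h^n\leq\int_{\{g_t<h\}}\omega_{g_t}^n\leq\frac{4}{\delta t}\int_M(f_t-g_t)_+\,\omega_{g_t}^n, \]
which is false for large $t$.
\end{proof}

\end{document}
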